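\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cf}{{\rm cf}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\mk}{{\rm mk}}
\newcommand{\Prr}{{\rm Pr}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cP}{{\mathscr P}}
\newcommand{\cZ}{{\mathscr Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\stage}[2]{\medskip\noindent\underline{Stage #1}: #2\par\smallskip}

\begin{document}

\title{A Dowker filter exists}
\author{Claude}
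\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that there is a Dowker filter on $\aleph_2$, the least
cardinal which can carry one. This answers a question of Dowker from 1952.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Background}\
\medskip

Let $\cF$ be a filter on a set $X$, and let every point $x\in X$ choose a set
$g(x)\in\cF$. Call two distinct points \emph{linked} if each belongs to the set
chosen by the other. Dowker \cite{Do52} asked whether it can happen that every
choice links some pair, although for each $Y\subseteq X$ there is a choice which
links no point of $Y$ to a point outside $Y$. A filter with these two properties
is called a \emph{Dowker filter}. The question opens Rudin's list of problems
\cite{Ru88}.

It is known that no set of size at most $\aleph_1$ carries a Dowker filter.
Balogh and Gruenhage \cite{BaGr91} proved that the existence of one on $\aleph_2$
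is consistent. Cummings and Morgan \cite{CuMo17} obtained one on $\mu^+$, for
uncountable $\mu=\mu^{<\mu}$, by adding $\mu^{++}$ Cohen subsets of $\mu$.
Garti and Hayut \cite{GaHa20} obtained one together with $2^\mu=\mu^+$, and also
treated successors of singular cardinals of uncountable cofinality. These are
all forcing constructions. To our knowledge it has remained open whether ZFC
proves that there is a Dowker filter on any set.

We show that it does. The tools come from the theory of strong colourings, which
rests on Todor\v{c}evi\'c's walks \cite{To87}; see Shelah \cite{Sh:572},
\cite{Sh:1027} and Rinot \cite{Ri14}. We quote one colouring theorem, and we
borrow an idea from the proof of the main theorem of \cite{Sh:1027}. Ordinals from
prescribed stationary sets can be planted on a stretch which is common to the walks
from all members of a block. Their places can then be named by means of a label
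which the varying initial parts of these walks avoid. In \cite{Sh:1027} the planted
ordinals determine a colour. Here they provide points at which an arbitrary subset
of $X$ is tested.

\subsection{Results}\
\medskip

We prove the following in ZFC (see Definition \ref{d1}, Theorem \ref{main} and
Conclusion \ref{concl}).

\begin{theorem}\label{y1}
1) There is a Dowker filter on $\aleph_2$.

\noindent
2) A set carries a Dowker filter if and only if it has cardinality at least
$\aleph_2$.

\noindent
3) Every regular $\lambda>\aleph_1$ which has a non-reflecting stationary subset
carries a uniform Dowker filter. In particular this holds for the successor of
every uncountable regular cardinal.
\end{theorem}

\begin{remark}
As in the forcing constructions, the filter is generated by choosing, for each
$Y\subseteq X$, an orientation of the pairs which $Y$ separates. In those
constructions the orientations are generic. Here all $2^\lambda$ of them are
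computed from a single colouring of $[\lambda]^2$.
\end{remark}

The proof uses the finiteness of intersections in an essential way, and part (3)
leaves out some cardinals. This suggests:

\begin{question}
1) Is there, in ZFC, a countably complete Dowker filter?

\noindent
2) Does every regular $\lambda>\aleph_1$ carry a uniform Dowker filter?
\end{question}

\section{Definitions and basic facts}

\begin{notation}
A set $Y$ \emph{splits} a set $A$ if both $A\cap Y$ and $A\setminus Y$ are
non-empty. A filter on $X$ is \emph{uniform} if all its members have
cardinality $|X|$.
\end{notation}

\begin{definition}\label{d1}
Let $\cF$ be a filter on $X$.

\noindent
1) A function $g:X\to\cF$ \emph{links} $x$ and $y$ if $x\ne y$, $x\in g(y)$ and
$y\in g(x)$.

\noindent
2) $\cF$ is a \emph{Dowker filter} if:
\begin{enumerate}
\item[(a)] every $g:X\to\cF$ links some two points;
\item[(b)] for every $Y\subseteq X$ there is $g:X\to\cF$ which links no
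$x\in Y$ and $y\in X\setminus Y$.
\end{enumerate}
\end{definition}

\begin{remark}
The definition has a topological reading. Let $\cF$ contain the cofinite sets.
Topologize $X\cup[X]^2$ by isolating the pairs and giving $x\in X$ the basic
neighbourhoods $\{x\}\cup\{\{x,y\}:y\in A\setminus\{x\}\}$ for $A\in\cF$. Then (b)
says that the space is normal, and (a) says that the points of the closed discrete
set $X$ do not have pairwise disjoint neighbourhoods.
\end{remark}

The next observation is not new. We prove it so that Theorem \ref{y1}(2) is
established in full.

\begin{observation}\label{d2}
1) If $X$ carries a Dowker filter, then so does every $X'\supseteq X$.

\noindent
2) If $|X|\le\aleph_1$, then $X$ carries no Dowker filter.
\end{observation}

\begin{proof}
1) Let $\cF$ be a Dowker filter on $X$ and let
$\cF'=\{A\subseteq X':A\cap X\in\cF\}$. Clause (a) is inherited. For (b), take a
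witness for $Y\cap X$ and give it the value $X$ on $X'\setminus X$.

\noindent
2) Let $\cF$ be a Dowker filter on $X$. We first show that the intersection of
countably many members $A_n$ of $\cF$ is uncountable. If not, we can partition $X$
into sets $Y_n$ $(n<\omega)$ such that each $Y_n$ either has at most one point or is
disjoint from some $B_n\in\cF$. In the first case put $B_n=X$. Let $g_n$ witness (b)
for $Y_n$, and for $x\in Y_n$ let $g(x)=B_n\cap\bigcap_{m\le n}g_m(x)$. Then $g$
links no two points, contradicting (a).

Next, suppose that a countable $C\subseteq X$ meets every member of $\cF$, and let
$g$ witness (b) for $C$. If $y\notin C$, there is $x\in C\cap g(y)$, and then
$y\notin g(x)$. So $\bigcap_{x\in C}g(x)\subseteq C$, contrary to the previous
paragraph. Hence $\cF$ contains all co-countable sets. If $|X|\le\aleph_1$,
well-order $X$ in type at most $\omega_1$ and let $g(x)=\{y:y>x\}$. This function
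contradicts (a).
\end{proof}

\begin{definition}\label{d3}
Let $\lambda$ be regular and uncountable.

\noindent
1) $\Prr_1(\lambda,\lambda,\lambda,\aleph_0)$ asserts that there is
$\bc:[\lambda]^2\to\lambda$ with the following property. Whenever
$\langle b_\eps:\eps<\lambda\rangle$ is a sequence of pairwise disjoint non-empty
finite subsets of $\lambda$ and $\tau<\lambda$, there are $\eps<\eps'<\lambda$ such
that $\bc\{\zeta,\eta\}=\tau$ for all $\zeta\in b_\eps$ and $\eta\in b_{\eps'}$.

\noindent
2) A set $S\subseteq\lambda$ of limit ordinals is \emph{non-reflecting} if every
limit ordinal $\eta<\lambda$ has a club disjoint from $S$.
\end{definition}

This is the colouring theorem which we quote.

\begin{theorem}[Shelah \cite{Sh:572}, Rinot \cite{Ri14}]\label{d4}
If $\lambda>\aleph_1$ is regular and has a non-reflecting stationary subset, then
$\Prr_1(\lambda,\lambda,\lambda,\aleph_0)$ holds.
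\end{theorem}

The case $\lambda=\aleph_2$ is due to Shelah \cite{Sh:572}, and the general statement
is a case of the main theorem of \cite{Ri14}. For successors of regular cardinals
above $\aleph_2$, stronger colourings are given in \cite{Sh:1027}.

\begin{definition}\label{d5}
Let $\lambda$ be regular and uncountable, and let $S\subseteq\lambda$ be a
non-reflecting stationary set. We fix the following objects.

\noindent
1) A sequence $\langle e_\eta:0<\eta<\lambda\rangle$ such that $e_{\eta+1}=\{\eta\}$
and, for limit $\eta$, the set $e_\eta$ is a club of $\eta$ disjoint from $S$.

\noindent
2) A function $h:\lambda\to\omega$ such that $S_n=\{\delta\in S:h(\delta)=n\}$ is
stationary for every $n$. We call $h(\eta)$ the \emph{label} of $\eta$.

\noindent
3) For $\zeta\le\eta<\lambda$, the \emph{walk} $\tr(\eta,\zeta)$ is the decreasing
sequence $\langle\eta_0,\dots,\eta_k\rangle$ with $\eta_0=\eta$, $\eta_k=\zeta$ and
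$\eta_{\ell+1}=\min(e_{\eta_\ell}\setminus\zeta)$ for $\ell<k$.

\noindent
4) For $\zeta<\eta<\lambda$ and $n,d<\omega$, let $\bp_{n,d}(\zeta,\eta)$ be the
ordinal which comes $d$ steps after the first ordinal with label $n$ in
$\tr(\eta,\zeta)$. If there is no such ordinal, let $\bp_{n,d}(\zeta,\eta)=0$.

\noindent
5) For $\delta\le\eta$, an ordinal $\rho<\delta$ is a \emph{bound} for
$(\eta,\delta)$ if, whenever $\rho<\zeta<\delta$, the walk $\tr(\eta,\zeta)$ is
obtained by joining $\tr(\eta,\delta)$ and $\tr(\delta,\zeta)$ at $\delta$.
\end{definition}

\begin{observation}\label{d6}
If $\delta\in S$ and $\delta\le\eta<\lambda$, then $(\eta,\delta)$ has a bound.
\end{observation}

\begin{proof}
Let $\tr(\eta,\delta)=\langle\eta_0,\dots,\eta_k\rangle$ and $\ell<k$. If $\eta_\ell$
is a successor, then $e_{\eta_\ell}\cap\delta$ is empty. If $\eta_\ell$ is a limit,
then $e_{\eta_\ell}\cap\delta$ is bounded in $\delta$, because $e_{\eta_\ell}$ is
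closed and $\delta\notin e_{\eta_\ell}$. Any $\rho<\delta$ above these finitely many
sets is a bound.
\end{proof}

\section{The existence of the filter}

We begin with an informal account of the construction. The underlying set is
$\lambda\times\kappa$; for Theorem \ref{y1}(1) it is $\omega_2\times\omega_1$. For
each set $Y$ we decide, for every two points of different heights, which of them
defeats the other. Clause (b) of Definition \ref{d1} will then be immediate. In
clause (a), each point $x$ is given finitely many sets and a finite set $t_x$ of
opponents, with $x\in t_x$. We must find $x$ and $y$ such that each defeats the
opponents of the other. There are three difficulties.

First, after pressing down, all the points of a column have the same opponents of
smaller height, and these opponents may defeat the whole column. So we take $x$ and
$y$ from different columns. A point will be able to defeat only finitely many points
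at each greater height, and this allows us to choose the columns by a free set
argument.

Second, the remaining opponents form disjoint finite blocks. Theorem \ref{d4} lets us
prescribe one instruction for all pairs from two of these blocks.

Third, $y$ has to defeat $x$ for the sets given to $x$, while $x$ has to defeat $y$
for the sets given to $y$. So the instruction must tell the two lists apart. A fixed
finite set of test points does this unless both lists converge to the same set. In
that case we use several candidates $y_0,y_1,\dots$ of increasing heights, and for
the candidate $y_i$ we test at $x,y_0,\dots,y_{i-1}$. The convergent sets given to
$y_i$ do not split these points. For a suitable $i$, every set given to $x$ which
separates $x$ from $y_i$ does split them. The instruction is fixed before the
candidates are known, so it cannot list them. Instead it names their places on a walk.

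The following claim provides these names. It adapts Stages B and D of the proof of
the main theorem in \cite[\S2]{Sh:1027}.

\begin{claim}\label{mark}
In the setting of Definition \ref{d5}, let $T\subseteq S$ be stationary and let
$m<\omega$. For each $\delta\in T$ let $u_\delta$ be a finite subset of
$[\delta,\lambda)$. Then there are $n<\omega$, $\rho<\lambda$ and natural numbers
$d(j,i)$, for $j<i\le m$, with the following property. For every $\eps<\lambda$ there
are $\delta_0<\dots<\delta_m$ in $T\setminus\eps$ such that
\[
\bp_{n,d(j,i)}(\zeta,\eta)=\delta_j
\qquad\text{whenever } j<i\le m,\ \eta\in u_{\delta_i}\text{ and }\rho<\zeta<\delta_0 .
\]
\end{claim}

\begin{proof}
For $\delta\in T$, choose a common bound for the pairs $(\eta,\delta)$ with
$\eta\in u_\delta$. Also choose a natural number which is not the label of any
ordinal on the walks $\tr(\eta,\delta)$ with $\eta\in u_\delta$. By Fodor's lemma
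there is a stationary $T'\subseteq T$ on which these choices have constant values
$\rho'$ and $n$.

Observation \ref{d6} and Fodor's lemma also give:
\begin{enumerate}
\item[$(*)$] if $A,B\subseteq S$ are stationary, then there are a stationary
$A'\subseteq A$, a function $G:A'\to B$ and an ordinal $\rho''$ such that, for every
$\delta\in A'$, we have $\delta<G(\delta)$ and $\rho''$ is a bound for
$(G(\delta),\delta)$.
\end{enumerate}
Let $B_{2m}=T'$. For $q=2m-1,\dots,0$ in turn, apply $(*)$ with $B=B_{q+1}$, taking
$A=T'$ if $q$ is even and $A=S_n$ if $q$ is odd. Call the resulting objects $B_q$,
$G_q$ and $\rho_q$. Let $\rho$ be the maximum of $\rho'$ and the $\rho_q$.

Given $\sigma_0\in B_0$, put $\sigma_{q+1}=G_q(\sigma_q)$ for $q<2m$, and put
$\delta_i=\sigma_{2i}\in T'$ for $i\le m$. Let $0<i\le m$, $\eta\in u_{\delta_i}$ and
$\rho<\zeta<\delta_0$. By the choice of the bounds, $\tr(\eta,\zeta)$ is obtained by
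joining
\[
\tr(\eta,\sigma_{2i}),\quad \tr(\sigma_{2i},\sigma_{2i-1}),\quad\dots,\quad
\tr(\sigma_1,\sigma_0),\quad \tr(\sigma_0,\zeta).
\]
The label $n$ does not occur in the first piece. It does occur in the second, since
$\sigma_{2i-1}\in S_n$. Only the first and the last piece depend on $\eta$ or $\zeta$.
Hence, for $j<i$, the number of steps from the first ordinal with label $n$ to
$\delta_j$ depends only on $j$, $i$ and $\sigma_0$. There are countably many
possibilities for this array of numbers. So one array
$\langle d(j,i):j<i\le m\rangle$ occurs for unboundedly many $\sigma_0\in B_0$.
\end{proof}

\begin{theorem}\label{main}
Assume that $\aleph_0<\kappa<\lambda$ are cardinals, and that $\lambda$ is regular
and has a non-reflecting stationary subset. Then there is a Dowker filter on a set
of cardinality $\lambda$ such that the intersection of any fewer than $\kappa$ of its
members has cardinality $\lambda$.
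\end{theorem}

\begin{proof}
Fix a non-reflecting stationary $S\subseteq\lambda$ and the objects of Definition
\ref{d5}.

\stage{A}{The filter.}

Let $X=\lambda\times\kappa$ and $X_{<\eta}=\eta\times\kappa$. The point
$(\eta,\gamma)$ has \emph{height} $\eta$ and \emph{column} $\gamma$.

An \emph{instruction} is a tuple $(s,n,w,P,\Pi)$ where
\begin{itemize}
\item $s$ is a finite subset of $\kappa$ and $n<\omega$;
\item $w$ is a finite subset of $\kappa\times\kappa\times\omega$;
\item $P$ is a finite subset of $X$ and $\Pi\subseteq\cP(P)$.
\end{itemize}
There are $\lambda$ instructions. So by Theorem \ref{d4} we may fix a witness $\bc$ to
$\Prr_1(\lambda,\lambda,\lambda,\aleph_0)$ whose colours are the instructions. For
$\zeta<\eta$, let $s(\zeta,\eta)$ be the first entry of $\bc\{\zeta,\eta\}$.

Let $x$ have height $\zeta$, let $y=(\eta,\gamma)$ with $\zeta<\eta$, and let
$\bc\{\zeta,\eta\}=(s,n,w,P,\Pi)$. Define the finite set of \emph{markers}
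\[
\mk(\zeta,y)=\{(\bp_{n,d}(\zeta,\eta),\gamma'):(\gamma,\gamma',d)\in w\}\subseteq X .
\]
For $Y\subseteq X$ we say:
\begin{enumerate}
\item[$\odot_1$] the lower point $x$ \emph{$Y$-defeats} $y$ if $\gamma\in s$ and at
least one of the following holds:
\begin{enumerate}
\item[(i)] $Y\cap P\notin\Pi$;
\item[(ii)] $Y$ does not split $\{x\}\cup\mk(\zeta,y)$.
\end{enumerate}
In every other case, $y$ \emph{$Y$-defeats} $x$.
\end{enumerate}
Of two points with the same height, neither $Y$-defeats the other. For $z\in X$ and
$Y\subseteq X$ let
\[
A_Y(z)=\{x\in X\setminus\{z\}: Y\text{ does not split }\{x,z\},\text{ or }x\
Y\text{-defeats }z\}.
\]
Let $\cF$ consist of the subsets of $X$ which include an intersection of finitely many
sets of the form $A_Y(z)$. Directly from $\odot_1$ we get:
\begin{enumerate}
\item[$\odot_2$] if $z$ has height $\zeta<\eta$ and
$\gamma\in\kappa\setminus s(\zeta,\eta)$, then $(\eta,\gamma)\in A_Y(z)$ for every $Y$.
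\end{enumerate}

Consider fewer than $\kappa$ sets $A_Y(z)$, and any $\eta$ above the heights of the
points $z$ involved. By $\odot_2$, their intersection contains a point of height
$\eta$. So $\cF$ is a proper filter with the intersection property stated in the
theorem.

Clause (b) of Definition \ref{d1} is witnessed by the function $z\mapsto A_Y(z)$.
Indeed, if it linked $x\in Y$ and $y\notin Y$, then each of the two points would
$Y$-defeat the other, which is impossible.

It remains to prove clause (a). Fix $g:X\to\cF$.

\stage{B}{The choice of the columns.}

For each $x\in X$ choose a finite $t_x\subseteq X$ with $x\in t_x$, and a non-empty
finite sequence $\langle Y_{x,\ell}:\ell<k_x\rangle$ of subsets of $X$, such that
\[
\bigcap\{A_{Y_{x,\ell}}(z):\ell<k_x,\ z\in t_x\}\subseteq g(x).
\]
For $x=(\eta,\gamma)$ let $r_x=t_x\cap X_{<\eta}$. Let $f_x$ be the finite subset of
$\kappa$ which consists of
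\begin{itemize}
\item the columns of the members of $t_x$, and
\item the members of $s(\zeta,\eta)$, for each $\zeta$ which is the height of a member
of $r_x$.
\end{itemize}
Note that $\gamma\in f_x$.

Let $\chi$ be a large regular cardinal. Choose $M\prec(H(\chi),\in)$ such that
$\delta_*:=M\cap\lambda$ is a member of $S$ above $\kappa$, and such that $M$ contains
$\lambda,\kappa,S,\bc$ and the function
$x\mapsto(t_x,\langle Y_{x,\ell}:\ell<k_x\rangle)$. This is possible because $S$ is
stationary. Then $M\cap X=X_{<\delta_*}$. The \emph{trace} of a set $Y\subseteq X$ is
$Y\cap X_{<\delta_*}$. By elementarity:
\begin{enumerate}
\item[$(*)_1$] distinct members of $M\cap\cP(X)$ have distinct traces, and every
$T\in M\cap\cP(\lambda)$ with $\delta_*\in T$ is stationary.
\end{enumerate}

For $\gamma<\omega_1$, let $\cZ_\gamma$ be the set of those $Z\in M\cap\cP(X)$ which
have the same trace as $Y_{(\delta_*,\gamma),\ell}$ for some
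$\ell<k_{(\delta_*,\gamma)}$. By $(*)_1$ this set is finite.
\begin{enumerate}
\item[$(*)_2$] There is an uncountable $I\subseteq\omega_1$ such that for all distinct
$\gamma,\gamma'\in I$:
\begin{enumerate}
\item[(a)] no member of $\cZ_\gamma\cap\cZ_{\gamma'}$ splits $\{\delta_*\}\times I$;
\item[(b)] $\gamma'\notin f_{(\delta_*,\gamma)}$.
\end{enumerate}
\end{enumerate}
To see this, pass to an uncountable set of indices on which the sets $\cZ_\gamma$ form
a $\Delta$-system, and so do the sets $f_{(\delta_*,\gamma)}$. Shrink it so that, for
each of the finitely many $Z$ in the root of the first system, the truth value of
$(\delta_*,\gamma)\in Z$ is constant. This gives (a). Then remove the root of the second
system from the set of indices. This gives (b), since
$\gamma'\in f_{(\delta_*,\gamma')}$.

Pick $\alpha\in I$ and let $m=2k_{(\delta_*,\alpha)}$. Pick distinct
$\beta_0,\dots,\beta_m\in I\setminus\{\alpha\}$, and let
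$\Gamma=\{\alpha,\beta_0,\dots,\beta_m\}$. For $\gamma\in\Gamma$ write
$k_\gamma,r_\gamma,f_\gamma$ for $k_x,r_x,f_x$ at the point $x=(\delta_*,\gamma)$.
These finite objects belong to $M$. Hence so does
\[
T^*=\{\eta\in S:\ (k_{(\eta,\gamma)},r_{(\eta,\gamma)},f_{(\eta,\gamma)})
=(k_\gamma,r_\gamma,f_\gamma)\text{ for all }\gamma\in\Gamma\},
\]
and $\delta_*\in T^*$.
\begin{enumerate}
\item[$(*)_3$] If $\eta\in T^*$, if $\gamma\ne\gamma'$ are in $\Gamma$ and if
$z\in r_\gamma$, then $(\eta,\gamma')\in A_Y(z)$ for every $Y$.
\end{enumerate}
Indeed, $z\in r_{(\eta,\gamma)}$. So $z$ has some height $\zeta<\eta$, and
$s(\zeta,\eta)\subseteq f_{(\eta,\gamma)}=f_\gamma$. By $(*)_2$(b) we have
$\gamma'\notin s(\zeta,\eta)$, and $\odot_2$ applies.

\stage{C}{Telling the sets apart.}

In this stage we prove:
\begin{enumerate}
\item[$(*)_4$] there are stationary $T_0,T_1\subseteq T^*$, a finite $P\subseteq X$ and
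$\Pi\subseteq\cP(P)$ such that:
\begin{enumerate}
\item[(a)] if $\xi\in T_0$ and $\ell<k_\alpha$, then $Y_{(\xi,\alpha),\ell}\cap P\in\Pi$;
\item[(b)] if $\eta\in T_1$, $i\le m$, $\ell'<k_{\beta_i}$ and
$Z=Y_{(\eta,\beta_i),\ell'}$, then either $Z\cap P\notin\Pi$, or $Z$ does not split
$((T_0\cup T_1)\cap\eta)\times\Gamma$.
\end{enumerate}
\end{enumerate}

A \emph{task} is a triple $(\ell,i,\ell')$ with $\ell<k_\alpha$, $i\le m$ and
$\ell'<k_{\beta_i}$. There are finitely many tasks. While dealing with a task we write,
for $\eta\in T^*$,
\[
Y_\eta=Y_{(\eta,\alpha),\ell}\qquad\text{and}\qquad Z_\eta=Y_{(\eta,\beta_i),\ell'}.
\]
We shall shrink $T_0$ and $T_1$, starting from $T^*$, until each task satisfies one of
the following:
\begin{enumerate}
\item[$(\alpha)$] there is $p\in X$ such that $p\in Y_\xi\mathbin{\triangle}Z_\eta$ for
all $\xi\in T_0$ and $\eta\in T_1$;
\item[$(\beta)$] for every $\eta\in T_1$, the set $Z_\eta$ does not split
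$((T_0\cup T_1)\cap\eta)\times\Gamma$.
\end{enumerate}
Both statements survive further shrinking.

We first treat all the tasks which fall under Case 1 or Case 2 below. While doing so we
keep $T_0=T_1=T$, where $T\in M$ and $\delta_*\in T$.

\smallskip\noindent
\emph{Case 1}: $Y_{\delta_*}$ and $Z_{\delta_*}$ have different traces.

Choose $p\in X_{<\delta_*}$ in their symmetric difference. Replace $T$ by the set of
$\eta\in T$ for which the statements $p\in Y_\eta$ and $p\in Z_\eta$ have the same truth
values as they have for $\eta=\delta_*$. The new set is in $M$ and contains $\delta_*$,
and $(\alpha)$ holds.

\smallskip\noindent
\emph{Case 2}: $Y_{\delta_*}$ and $Z_{\delta_*}$ have the same trace, and it is the trace
of some $Z^*\in M\cap\cP(X)$.

Then $Z^*\in\cZ_\alpha\cap\cZ_{\beta_i}$. By $(*)_2$(a), the statement
$(\delta_*,\gamma)\in Z^*$ has the same truth value $v$ for all $\gamma\in\Gamma$. Replace
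$T$ by the set of $\eta\in T$ such that
\begin{itemize}
\item $Z_\eta\cap X_{<\eta}=Z^*\cap X_{<\eta}$, and
\item the statement $(\eta,\gamma)\in Z^*$ has truth value $v$ for all $\gamma\in\Gamma$.
\end{itemize}
The new set is in $M$ and contains $\delta_*$. Now $Z^*$ does not split $T\times\Gamma$, and
for $\eta\in T$ the set $Z_\eta$ agrees with $Z^*$ on $X_{<\eta}$. So $(\beta)$ holds.

\smallskip
The remaining tasks fall under Case 3. From now on we keep $T_0,T_1\in M$, with $T_0$
stationary and $\delta_*\in T_1$. By $(*)_1$ this holds at the outset.

\smallskip\noindent
\emph{Case 3}: the trace of $Z_{\delta_*}$ is not the trace of any member of $M\cap\cP(X)$.

The set
\[
Y^*=\{p\in X:\ \{\xi\in T_0:p\in Y_\xi\}\text{ is stationary}\}
\]
belongs to $M$. So there is $p\in X_{<\delta_*}$ which lies in exactly one of $Y^*$ and
$Z_{\delta_*}$. If $p\in Y^*\setminus Z_{\delta_*}$, replace $T_0$ and $T_1$ by
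\[
\{\xi\in T_0:p\in Y_\xi\}\qquad\text{and}\qquad\{\eta\in T_1:p\notin Z_\eta\}.
\]
If $p\in Z_{\delta_*}\setminus Y^*$, replace them by
\[
\{\xi\in T_0:p\notin Y_\xi\}\qquad\text{and}\qquad\{\eta\in T_1:p\in Z_\eta\}.
\]
In either case both new sets are in $M$, the first is stationary, and the second contains
$\delta_*$. Moreover $(\alpha)$ holds.

\smallskip
When all the tasks have been treated, $T_0$ and $T_1$ are stationary. Let $P$ be the set of
the points $p$ chosen in Cases 1 and 3. Shrink $T_0$ to a stationary set on which
$\langle Y_{(\xi,\alpha),\ell}\cap P:\ell<k_\alpha\rangle$ is constant, and let $\Pi$ be the
range of this constant sequence. Then $(*)_4$(a) holds. For $(*)_4$(b), fix $i$ and $\ell'$.
If $(\alpha)$ holds for the task $(\ell,i,\ell')$ for every $\ell<k_\alpha$, then
$Z\cap P\notin\Pi$. Otherwise $(\beta)$ holds for one of these tasks, and this is the second
alternative of $(*)_4$(b).

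\stage{D}{The linked pair.}

For $\eta\in T^*$, let $u_\eta$ be the set of those ordinals $\ge\eta$ which are heights of
members of $\bigcup_{\gamma\in\Gamma}t_{(\eta,\gamma)}$. This set is finite, and its minimum
is $\eta$. Apply Claim \ref{mark} to $T_1$, $m$ and $\langle u_\eta:\eta\in T_1\rangle$,
obtaining $n$, $\rho$ and the numbers $d(j,i)$. Consider the instruction $(s,n,w,P,\Pi)$,
where $P$ and $\Pi$ come from $(*)_4$ and
\[
s=\bigcup_{\gamma\in\Gamma}f_\gamma,\qquad
w=\{(\beta_i,\beta_j,d(j,i)):j<i\le m\}.
\]

By recursion on $\eps<\lambda$ we choose finite sets $b_\eps$. First take $\xi_\eps\in T_0$
above $\rho$ and above all the earlier sets. Then take
$\delta_{\eps,0}<\dots<\delta_{\eps,m}$ in $T_1$, above $\max u_{\xi_\eps}$, as in Claim
\ref{mark}. Put
\[
b_\eps=u_{\xi_\eps}\cup u_{\delta_{\eps,0}}\cup\dots\cup u_{\delta_{\eps,m}}.
\]
By the choice of $\bc$, there are $\eps<\eps'$ such that
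\begin{enumerate}
\item[$\oplus_1$] $\bc\{\zeta,\eta\}=(s,n,w,P,\Pi)$ for all $\zeta\in b_\eps$ and
$\eta\in b_{\eps'}$.
\end{enumerate}
Write $\xi=\xi_\eps$ and $\delta_i=\delta_{\eps',i}$, and let
\[
x=(\xi,\alpha),\qquad y_i=(\delta_i,\beta_i)\quad(i\le m).
\]
Every $\zeta\in u_\xi$ satisfies $\rho<\zeta<\delta_0$. So $\oplus_1$, the definition of $w$
and Claim \ref{mark} give:
\begin{enumerate}
\item[$\oplus_2$] if $i\le m$, $\zeta\in u_\xi$ and $\eta\in u_{\delta_i}$, then
$\mk(\zeta,(\eta,\beta_i))=\{y_j:j<i\}$, and $\mk(\zeta,(\eta,\gamma))=\emptyset$ for every
$\gamma\in\kappa\setminus\Gamma$.
\end{enumerate}

For a set $Y\subseteq X$, call an index $i\le m$ \emph{new} if $Y$ splits $\{y_j,y_i\}$ for
every $j<i$. A new index is the least $i$ with $y_i\in Y$ or the least $i$ with
$y_i\notin Y$, so each set has at most two new indices. There are $2k_\alpha+1$ indices and
$k_x=k_\alpha$. Hence we can fix $i\le m$ such that
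\begin{enumerate}
\item[$\oplus_3$] for every $\ell<k_x$ there is $j<i$ such that $Y_{x,\ell}$ does not split
$\{y_j,y_i\}$.
\end{enumerate}
Let $y=y_i$. Then $x\ne y$, and we show that $g$ links $x$ and $y$.

\begin{enumerate}
\item[$\oplus_4$] $y\in g(x)$.
\end{enumerate}
Let $z\in t_x$ and let $Y=Y_{x,\ell}$ for some $\ell<k_x$. We must show that $y\in A_Y(z)$.

If $z\in r_x=r_\alpha$, this follows from $(*)_3$ applied to $\delta_i$, $\alpha$ and
$\beta_i$. Otherwise the height $\zeta$ of $z$ belongs to $u_\xi$, so it is smaller than the
height of $y$. We may assume that $Y$ splits $\{z,y\}$. By $\oplus_3$, it then splits
$\{z,y_j\}$ for some $j<i$. So by $\oplus_2$ it splits $\{z\}\cup\mk(\zeta,y)$. Also
$Y\cap P\in\Pi$, by $(*)_4$(a). In view of $\oplus_1$, both (i) and (ii) of $\odot_1$ fail for
the lower point $z$. Hence $y$ $Y$-defeats $z$.

\begin{enumerate}
\item[$\oplus_5$] $x\in g(y)$.
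\end{enumerate}
Let $z\in t_y$ and let $Z=Y_{y,\ell'}$ for some $\ell'<k_y$. We must show that $x\in A_Z(z)$.

If $z\in r_y=r_{\beta_i}$, this follows from $(*)_3$ applied to $\xi$, $\beta_i$ and $\alpha$.
Otherwise $z=(\eta,\gamma)$ with $\eta\in u_{\delta_i}$ and
$\gamma\in f_y=f_{\beta_i}\subseteq s$. In particular $\eta>\xi$. By $\oplus_1$ and $\odot_1$,
it suffices to show that $Z\cap P\notin\Pi$ or that $Z$ does not split $\{x\}\cup\mk(\xi,z)$.

If $\gamma\ne\beta_i$, then $\gamma\notin\Gamma$ by $(*)_2$(b). So $\mk(\xi,z)$ is empty by
$\oplus_2$, and $Z$ cannot split the singleton $\{x\}$. If $\gamma=\beta_i$, then by $\oplus_2$
\[
\{x\}\cup\mk(\xi,z)=\{x\}\cup\{y_j:j<i\}\subseteq((T_0\cup T_1)\cap\delta_i)\times\Gamma,
\]
and $(*)_4$(b), applied to $\delta_i\in T_1$, gives what we need.

By $\oplus_4$ and $\oplus_5$, the function $g$ links $x$ and $y$. So clause (a) of Definition
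\ref{d1} holds, and $\cF$ is a Dowker filter.
\end{proof}

\begin{conclusion}\label{concl}
Theorem \ref{y1} holds.
\end{conclusion}

\begin{proof}
For part (3), apply Theorem \ref{main} with $\kappa=\aleph_1$ and transfer the filter to
$\lambda$ by a bijection. If $\mu$ is regular, then $\{\delta<\mu^+:\cf(\delta)=\mu\}$ is a
non-reflecting stationary subset of $\mu^+$. So part (3) applies to $\mu^+$ whenever $\mu$ is
regular and uncountable, and $\mu=\aleph_1$ gives part (1). Part (2) follows from part (1) and
Observation \ref{d2}.
\end{proof}

\end{document}
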